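# The relation $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent with $2^{\aleph_0}=\aleph_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from a measurable cardinal, we construct a model in which $2^{\aleph_0}=\aleph_2$ and every colouring of the pairs of reals with finitely many colours takes at most two values on some uncountable set. This is the least value of the continuum for which the statement can hold. It also proves the two-dimensional case of a conjecture of Galvin whose three-dimensional case is refutable in ZFC.

## 1. Introduction

The symbol $\lambda\to[\mu]^n_{k}$ means that every $c:[\lambda]^n\to k$ omits a colour on some set of size $\mu$. The symbol $\lambda\to[\mu]^n_{k,2}$ means that every such $c$ takes at most two values on some set of size $\mu$.

Sierpiński [13] proved $2^{\aleph_0}\not\to[\aleph_1]^2_2$ by comparing the usual order of the reals with a well-ordering. Erdős and Hajnal [1, Problem 15] asked whether the same holds with three colours. It does under CH [2], and Todorcevic [14] proved $\aleph_1\not\to[\aleph_1]^2_{\aleph_1}$ in ZFC. So a positive relation requires $2^{\aleph_0}\ge\aleph_2$.

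Shelah [8] proved from large cardinals that $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent, and extended this in [9, 11]. In those models the continuum is very large. The best previous bound on the continuum is in his recent paper [12]. There he obtains, without large cardinals, $2^{\aleph_0}=\aleph_6$ together with $\aleph_5\to[\aleph_2]^2_{k,2}$ for finite $k$.

The case of $\aleph_2$ remained open. It was the motivation for [9]: Galvin had conjectured that $2^{\aleph_0}\ge\aleph_2$ is consistent with $\aleph_2\to[\aleph_1]^n_{h(n)}$ for a suitable $h:\omega\to\omega$. This fails for $n=3$, since $\aleph_2\not\to[\aleph_1]^3_{\aleph_0}$ in ZFC (Todorcevic [15]; see also [9, §5]). We prove the case $n=2$.

**Theorem 1.1.** *Let $\kappa$ be measurable. There is a proper forcing of cardinality $\kappa$ which forces $2^{\aleph_0}=\aleph_2=\kappa$ and the following statements.*

*(a) $\aleph_2\to[\aleph_1]^2_{k,2}$ for every finite $k$. In particular, $2^{\aleph_0}\to[\aleph_1]^2_3$.*

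*(b) For every $c:[\omega_2]^2\to\omega$ there are an uncountable $X\subseteq\omega_2$ and an injection $f:X\to2^\omega$ such that the map $(f(x),f(y))\mapsto c(x,y)$, defined for $x<y$ in $X$, is continuous.*

No parameter in (a) can be improved. By the results above, the continuum cannot be smaller, two colours cannot be reduced to one, and pairs cannot be replaced by triples. The set cannot have size $\aleph_2$, because $2^{\aleph_0}\not\to[2^{\aleph_0}]^2_{\aleph_0}$ (Galvin and Shelah [4]).

Applying (a) to the product of a given colouring with Sierpiński's shows that, in our model, every finite colouring of pairs of reals is a function of Sierpiński's colouring on some uncountable set. Unlike [12], we use a large cardinal, and we do not know whether one is necessary.

**Outline.** Sections 2 and 3 assume a normal ideal on $\omega_2$ whose quotient is strongly proper, in Mitchell's sense [5], for enough countable models. For each finite colouring we construct a poset adding a large set with two colours. For each such model, this poset has master conditions for any $\aleph_1$ prescribed dense subsets of its trace on the model. (The version for countably many dense sets is in [10, Ch. IX].)

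Section 4 shows that this property suffices to make the *tails* of an iteration strongly proper. The reason is that an earlier stage of the iteration contributes only $\aleph_1$ relevant dense sets. In Section 5, strong properness of a tail provides the ideal that Sections 2 and 3 assumed.

The choice of the two colours adapts the saturated pairs of Raghavan and Todorcevic [7]. The use of models as side conditions is due to Todorcevic, and our iteration is a variant of Neeman's [6]. We prove everything we need about these constructions.

**Conventions.** We write $q\le p$ when $q$ is stronger. A set $D$ is *predense below* $q$ if every extension of $q$ is compatible with a member of $D$.

We use the following standard facts. Let $M$ be an elementary submodel of a large $H(\theta)$, or of $V_\lambda$ with $\lambda$ inaccessible, and let $G$ be generic for a poset in $M$. Then $M[G]$ is elementary in the corresponding extension. If $G$ meets $D\cap M$ for every dense $D\in M$, then $M[G]\cap V=M$.

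## 2. Ideals and colourings

In Sections 2 and 3, $\kappa=\omega_2$ and $I$ is a proper, normal, $\kappa$-complete ideal on $\kappa$ containing all singletons. Members of $I$ are *null*, and other subsets of $\kappa$ are *positive*.

A *model* is a countable $N\prec(H(\kappa^+),\in,I)$. Let $N^+$ be the family of positive sets in $N$, ordered by inclusion.

**Definition 2.1.** A set $E\subseteq\kappa$ is *generic for* $N$ if:

- **(E1)** $E\cap t$ is positive for every $t\in N^+$;
- **(E2)** $E\setminus\bigcup D$ is null for every dense $D\subseteq N^+$;
- **(E3)** $E$ is disjoint from every null set in $N$.

The model $N$ is *good* if it has a generic set.

Condition (E3) implies $E\cap N=\emptyset$, and it can always be arranged by removing a null set. Removing a null set preserves genericity. If $D\subseteq N^+$ is dense below $v\in N^+$, then $(E\cap v)\setminus\bigcup D$ is null: apply (E2) after adding to $D$ the members of $N^+$ disjoint from $v$.

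Throughout Sections 2 and 3 we assume:

> **(H)** Every element of $H(\kappa^+)$ belongs to a good model.

**Lemma 2.2.** *Let $E$ be generic for $N$, let $v\in N^+$, and let $u\subseteq E\cap v$ be positive. There is $u^*\in N^+$ with $u^*\subseteq v$ such that $t\cap u$ is positive for every $t\in N^+$ below $u^*$.*

*Proof.* Otherwise the countable family $D=\{t\in N^+:t\cap u\in I\}$ is dense below $v$. Then both $u\setminus\bigcup D$ and $u\cap\bigcup D$ are null. ∎

We call $u^*$ a *reduct* of $u$.

**Lemma 2.3.** *Let $E$ be generic for $N$, and let $\Delta\subseteq(N^+)^m$ be dense below $(v_1,\dots,v_m)\in(N^+)^m$ in the coordinatewise order. There is a null set $Z$ such that whenever $y_1<\dots<y_m$ and $y_b\in(E\cap v_b)\setminus Z$ for all $b$, some $\bar t\in\Delta$ satisfies $y_b\in t_b$ for all $b$.*

*Proof.* The case $m=1$ was noted above. Suppose the lemma holds for $m$, and let $\Delta$ be dense below $(v_1,\dots,v_{m+1})$. For each $u\in N^+$ below $v_{m+1}$, the set
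$$\{\bar t:(\bar t,t)\in\Delta\text{ for some }t\subseteq u\}$$
is dense below $(v_1,\dots,v_m)$. Let $Z'$ be the union of the countably many null sets that the induction hypothesis gives for these sets.

Suppose $\bar y=(y_1,\dots,y_m)$ is increasing and $y_b\in(E\cap v_b)\setminus Z'$ for all $b\le m$. Then
$$D_{\bar y}=\{t:(\bar t,t)\in\Delta\text{ for some }\bar t\text{ with }y_b\in t_b\text{ for all }b\le m\}$$
is dense below $v_{m+1}$. So $Z_{\bar y}=(E\cap v_{m+1})\setminus\bigcup D_{\bar y}$ is null. By completeness and normality,
$$Z''=\{y:y\in Z_{\bar y}\text{ for some such }\bar y\text{ with }y_m<y\}$$
is null. Take $Z=Z'\cup Z''$. ∎

For a graph $K\subseteq[\kappa]^2$, let $K(x)$ be the set of neighbours of $x$.

**Definition 2.4.** A *rich triple* $(K,A,\mathcal S)$ consists of a graph $K$ on $\kappa$, a positive set $A$, and a countable symmetric family $\mathcal S$ of ordered pairs of disjoint subsets of $\kappa$, such that:

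- **(S1)** if $(B,C)\in\mathcal S$ and $t\subseteq C$ is positive, then $\{x\in B:K(x)\cap t\in I\}$ is null;
- **(S2)** for every positive $t\subseteq A$ there is $(B,C)\in\mathcal S$ such that $t\cap B$ and $t\cap C$ are positive.

We now reduce Theorem 1.1 to finding cliques for rich triples. Fix $c:[\kappa]^2\to\omega$ and put $c_i(x)=\{y>x:c(x,y)=i\}$. For positive $B$ and $C$, write $B\to_iC$ if
$$\{x\in B:c_i(x)\cap t\in I\}\text{ is null for every positive }t\subseteq C.$$
This relation persists when $B$ and $C$ are shrunk to positive subsets.

**Lemma 2.5.** *For all positive $B_0,C_0$ there are positive $B\subseteq B_0$, $C\subseteq C_0$ and $i<\omega$ with $B\to_iC$.*

*Proof.* Suppose not. Take a good model $N$ containing $c,B_0,C_0$, with generic set $E$. For $i<\omega$ and $C\in N^+$ below $C_0$, let $D_{C,i}$ consist of those $B\in N^+$ for which there is $t\in N^+$ below $C$ with $c_i(x)\cap t$ null for all $x\in B$. By our supposition and elementarity, $D_{C,i}$ is dense below $B_0$. So some $x\in E\cap B_0$ belongs to all the countably many sets $\bigcup D_{C,i}$.

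Choose $i$ such that $u=c_i(x)\cap E\cap C_0$ is positive, and let $C\subseteq C_0$ be a reduct of $u$. Since $x\in\bigcup D_{C,i}$, some $t\in N^+$ below $C$ has null intersection with $c_i(x)$, and hence with $u$. This contradicts the choice of $C$. ∎

**Proposition 2.6.** *There is a rich triple $(K,A,\mathcal S)$ such that every $K$-clique $X\subseteq A$ admits an injection $f$ as in Theorem 1.1(b). If $c$ has finite range, we can also arrange that $c$ takes at most two values on $K$.*

*Proof.* Say that $(B,C)$ *has colour* $i$ if $B\to_iC$ and there are no positive $B'\subseteq B$, $C'\subseteq C$ and $i'<i$ with $B'\to_{i'}C'$. A pair has at most one colour, and its positive subpairs inherit that colour. By Lemma 2.5, every pair of positive sets can be shrunk to a pair with a colour.

Call $(B,C)$ an *$(i,j)$-pair* if $B$ and $C$ are disjoint, $(B,C)$ has colour $i$, and $(C,B)$ has colour $j$. Every positive set splits into two positive sets, since $\omega_2$ is not measurable. Shrinking twice, we see that every positive set contains both sides of an $(i,j)$-pair for some $i,j$ in the range of $c$.

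Choose $J\subseteq\omega$ and a positive set $A_0$ such that every positive subset of $A_0$ contains an $(i,j)$-pair with $i,j\in J$. In general we can take $J=\omega$. If the range of $c$ is finite, we can take $|J|\le2$. Otherwise, shrinking once for each of the finitely many $(i,j)$ would give a positive set containing no such pair at all.

Take a good model $N$ containing $c,J,A_0$, with generic set $E$. Let $A=A_0\cap E$, and let $\mathcal S$ consist of the $(i,j)$-pairs in $N$ with $i,j\in J$. For $x<y$, put $\{x,y\}$ in $K$ if some $(B,C)\in\mathcal S$ with $x\in B$ and $y\in C$ has colour $c(x,y)$.

Then (S1) holds and $c$ maps $K$ into $J$. For (S2), let $t\subseteq A$ be positive and take a reduct $t^*\subseteq A_0$. By elementarity, $t^*$ contains both sides of a pair in $\mathcal S$. Both sides meet $t$ positively.

Finally, let $X\subseteq A$ be a clique. List the sides of the pairs in $\mathcal S$ as $B_n$ for $n<\omega$, and let $f(x)(n)=1$ iff $x\in B_n$. The sides of each pair are disjoint, so $f$ is injective on $X$.

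Suppose $(B,C)$ witnesses that $x<y$ is an edge. Let $x'<y'$ be in $X$ with $x'\in B$ and $y'\in C$, and let $(B',C')$ witness this second edge. The sets $B\cap B'$ and $C\cap C'$ belong to $N$ and meet $E$, so they are positive by (E3). The two pairs therefore have the same colour, and $c(x',y')=c(x,y)$. This proves continuity. ∎

## 3. Adding a clique

Fix a rich triple $(K,A,\mathcal S)$. Call two sets $u,v$ *linked* if $u\subseteq B$ and $v\subseteq C$ for some $(B,C)\in\mathcal S$. Linked sets are disjoint, and they remain linked when shrunk.

A *marker* is a pair $(N,E)$, where $N$ is a model containing $(K,A,\mathcal S)$, the set $E$ is generic for $N$, and:

- **(E4)** if $x\in E$, $t\in N^+$ and $\{x\}$ is linked to $t$, then $K(x)\cap t\cap E$ is positive.

Any generic set can be made to satisfy (E4) by removing a null set. Indeed, apply (S1) to $t\cap E$ for each $(B,C)\in\mathcal S$ and each $t\in N^+$ below $C$, and remove the countably many exceptional sets. Removing a further null set preserves (E4).

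For a finite $X\subseteq\kappa$ and a finite set $\mathcal N$ of markers, put
$$T(X,\mathcal N)=A\cap\bigcap_{x\in X}K(x)\cap\bigcap_{(N,E)\in\mathcal N}E.$$

**Definition 3.1.** The poset $Q=Q(K,A,\mathcal S)$ consists of the triples $q=(X,\mathcal N,\mathcal T)$ such that:

- **(Q1)** $\mathcal N$ is a finite set of markers which can be listed so that $(N_i,E_i)\in N_{i+1}$.
- **(Q2)** $X\subseteq A$ is a finite $K$-clique, and $X\subseteq N\cup E$ for all $(N,E)\in\mathcal N$. For any two points of $X$, some model occurring in $\mathcal N$ contains exactly one of them.
- **(Q3)** $\mathcal T$ is a finite nonempty family of positive subsets of $T(X,\mathcal N)$. Its members are called *promises*.
- **(Q4)** The members of $\mathcal T\cup\{\{x\}:x\in X\}$ are pairwise linked.

Put $q'\le q$ if $X_{q'}\supseteq X_q$, $\mathcal N_{q'}\supseteq\mathcal N_q$, and every promise of $q$ includes a promise of $q'$.

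Write $T(q)=T(X_q,\mathcal N_q)$. Note that $Q\subseteq H(\kappa^+)$ and $(\emptyset,\emptyset,\{A\})\in Q$. Shrinking promises to positive subsets gives a stronger condition.

**Lemma 3.2.** *For every $\xi<\kappa$, the conditions with a point above $\xi$ are dense.*

*Proof.* Given $q$, use (H) to choose a marker $(N,E)$ with $q\in N$. Take $t\in\mathcal T_q$ and a pair $(B,C)$ for $t$ as in (S2). By (E1), there is $x\in t\cap B\cap E$ above $\xi$.

Obtain $\mathcal T'$ from $\mathcal T_q$ by replacing $t$ with $t\cap C$. Every member of $\mathcal T'$ is in $N^+$ and is linked to $\{x\}$. By (E4),
$$\bigl(X_q\cup\{x\},\ \mathcal N_q\cup\{(N,E)\},\ \{z\cap E\cap K(x):z\in\mathcal T'\}\bigr)$$
is a condition, and it extends $q$. ∎

**Proposition 3.3.** *Let $N$ be a good model containing $(K,A,\mathcal S)$. Let $\mathcal D$ be a family of at most $\aleph_1$ dense subsets of $Q\cap N$. Then every $q\in Q\cap N$ has an extension below which every member of $\mathcal D$ is predense.*

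*Proof.* **The extension.** Consider $D\in\mathcal D$, $p\in Q\cap N$, and a nonempty sequence $\bar v=(v_1,\dots,v_m)$ of distinct promises of $p$. Let $\Delta(D,p,\bar v)$ be the set of $\bar t\in(N^+)^m$ for which there are $d\in D$ below $p$, promises $z_b$ of $d$, and sets $t'_b\in N^+$ such that
$$t_b\cup t'_b\subseteq z_b\subseteq v_b\quad\text{and}\quad t_b\text{ is linked to }t'_b\qquad(1\le b\le m).\tag{1}$$

This set is dense below $\bar v$. Indeed, given $u_b\in N^+$ below $v_b$, replace each $v_b$ by $u_b$ in $p$ and extend the result to some $d\in D$. Choose promises $z_b\subseteq u_b$ of $d$ and split them using (S2). The pieces belong to $N$ because $\mathcal S\subseteq N$.

There are at most $\aleph_1$ sets $\Delta(D,p,\bar v)$. Take a marker with model $N$, and remove from its generic set all the null sets that Lemma 2.3 gives for them. Since $I$ is $\omega_2$-complete, the result is a marker $(N,E)$. Put
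$$q'=\bigl(X_q,\ \mathcal N_q\cup\{(N,E)\},\ \{t\cap E:t\in\mathcal T_q\}\bigr).$$
By (E1), this is a condition extending $q$. Fix $r\le q'$ and $D\in\mathcal D$. We shall find a member of $D$ compatible with $r$.

**Reducing $r$ to $N$.** Let $X^-=X_r\cap N$, and let $\mathcal N^-$ consist of the markers of $r$ preceding $(N,E)$. Put $T^-=T(X^-,\mathcal N^-)$, so $T^-\in N$. Write
$$Y=X_r\setminus N=\{y_1<\dots<y_m\}.$$
The set $Y$ and all promises of $r$ are included in $E\cap T^-$.

For each $e\in\mathcal T_r\cup\{\{x\}:x\in X_r\}$ choose $\hat e\in N$ with $e\subseteq\hat e\subseteq\kappa$, so that the sets $\hat e$ are pairwise linked. To do this, intersect the relevant sides of finitely many pairs witnessing (Q4).

Let $v_b=T^-\cap\widehat{\{y_b\}}$. This set belongs to $N$ and contains $y_b\in E$, so it is positive. For each $u\in\mathcal T_r$, choose a reduct $u^*\subseteq T^-\cap\hat u$. Then
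$$p=\bigl(X^-,\ \mathcal N^-,\ \{v_1,\dots,v_m\}\cup\{u^*:u\in\mathcal T_r\}\bigr)$$
belongs to $Q\cap N$.

By the choice of $E$, there are $d\in D$ below $p$ and sets $z_b,t_b,t'_b$ as in (1) with $y_b\in t_b$ for all $b$. If $m=0$, take any $d\in D$ below $p$.

Obtain $\mathcal T'$ from $\mathcal T_d$ by replacing each $z_b$ with $t'_b$. The $z_b$ are distinct, because the $v_b$ are disjoint. By (1) and (Q4) for $d$,
$$\text{the members of }\mathcal T'\cup\{\{x\}:x\in X_d\cup Y\}\text{ are pairwise linked.}\tag{2}$$

**Claim.** *For every $z\in\mathcal T'$, the set $z\cap T(r)$ is positive.*

List the markers of $r$ from $(N,E)$ onwards as $(N_0,E_0),\dots,(N_n,E_n)$. Put $Y_i=Y\cap(N_{i+1}\setminus N_i)$ for $i<n$, and $Y_n=Y\setminus N_n$. By (Q2), $Y_i\subseteq E_i$ and $|Y_i|\le1$. Define
$$z^0=z,\qquad z^{i+1}=z^i\cap E_i\cap\bigcap_{y\in Y_i}K(y).$$
We have $z^0\in N_0^+$. If $z^i\in N_i^+$, then $z^{i+1}$ is positive: use (E1) when $Y_i$ is empty, and (E4) with (2) otherwise. If $i<n$, then $z^{i+1}$ also belongs to $N_{i+1}$.

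Thus $z^{n+1}$ is positive. It equals $z\cap T(r)$, since $z\subseteq T(d)\subseteq T^-$. This proves the claim.

**The common extension.** For each $u\in\mathcal T_r$ choose a promise $z_u\subseteq u^*$ of $d$. These promises are distinct from one another and from the $z_b$, so they belong to $\mathcal T'$.

Form $\mathcal T''$ by shrinking each $z_u$ to $z_u\cap u$, and every other $z\in\mathcal T'$ to $z\cap T(r)$. All these sets are positive, by the definition of a reduct and by the claim. Consider
$$r'=(X_d\cup Y,\ \mathcal N_d\cup\mathcal N_r,\ \mathcal T'').$$

Condition (Q1) holds because $\mathcal N^-\subseteq\mathcal N_d\subseteq N$.

For (Q2), note that $y_b\in z_b\subseteq T(d)$. So $y_b$ is adjacent to all points of $d$ and belongs to the generic sets of all markers of $d$. The points of $d$ belong to each of $N_0,\dots,N_n$, and $N$ separates them from $Y$. The remaining instances of (Q2) hold already in $d$ or in $r$.

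Condition (Q3) holds because the new promises are included in $T(d)\cap T(r)$. Condition (Q4) follows from (2). Thus $r'$ is a condition extending both $d$ and $r$. ∎

## 4. An iteration with strongly proper tails

This section is independent of Sections 2 and 3.

### Nodes and chains

Let $\lambda$ be inaccessible. A *small node* for $\lambda$ is a countable $M\prec(V_\lambda,\in)$. A *transitive node* is a set $V_\alpha\prec V_\lambda$ with $\alpha<\lambda$ inaccessible.

If $V_\alpha$ is a transitive node, the nodes for $\alpha$ are exactly the nodes for $\lambda$ that belong to $V_\alpha$. If also $M$ is small and $\alpha\in M$, then $M\cap V_\alpha$ is a small node belonging to $V_\alpha$. A small node that is an element of another node is also a subset of it.

A *chain* is a finite set $s$ of nodes such that:

- when $s$ is listed in order of rank, each node is an element of the next;
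- $M\cap W\in s$ whenever $M\in s$ is small and $W\in s$ is transitive.

We call the second requirement *closure*.

### The forcing

By recursion on inaccessible $\lambda$, we define a preorder $P_\lambda\subseteq V_\lambda$ and the notion of an iterand at $\lambda$. For every small node $M$, the triple $\langle M\rangle=(\{M\},\emptyset,\emptyset)$ will be a condition.

Suppose $P_\alpha$ has been defined, $G\subseteq P_\alpha$ is generic, and $M$ is a small node for $\alpha$. Put $\delta=\sup(M\cap\alpha)$, so $\delta<\alpha$ and $M\subseteq V_\delta$. A set $Y\subseteq M\cap\alpha$ in $V[G]$ is *$M$-local* if, for some $Z\subseteq V_\delta$ in $V$,
$$Y=\{\xi:(F,\xi)\in Z\text{ for some finite }F\subseteq G\}.$$
The union of two $M$-local sets is $M$-local.

Let $Q\in V[G]$ be a preorder on $\alpha$. An element of $Q$ is an *$M$-master* if every $M$-local dense subset of $Q\cap M$ is predense below it. Extensions of $M$-masters are $M$-masters.

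An *iterand at* $\alpha$ is a pair $(\dot Q,\mathcal C)$ such that:

- $\dot Q\subseteq V_\alpha$ is a $P_\alpha$-name for a preorder on $\alpha$;
- $\mathcal C$ is a club subset of $[V_\alpha]^{\aleph_0}$ consisting of small nodes;
- for each $M\in\mathcal C$, the condition $\langle M\rangle$ forces that every element of $M\cap\alpha$ has a $\dot Q$-extension which is an $M$-master.

The *trivial iterand* consists of the canonical name for the preorder $\alpha\times\alpha$ and the set of all small nodes.

A condition in $P_\lambda$ is a triple $p=(s_p,a_p,w_p)$. Here $s_p$ is a chain, and $a_p,w_p$ are functions on $\operatorname{dom}p=\{\alpha:V_\alpha\in s_p\}$. For each $\alpha\in\operatorname{dom}p$ we require:

- **(P1)** The restriction $p{\restriction}\alpha=(s_p\cap V_\alpha,a_p{\restriction}\alpha,w_p{\restriction}\alpha)$ belongs to $P_\alpha$, $a_p(\alpha)$ is an iterand at $\alpha$, and $w_p(\alpha)\subseteq V_\alpha$ is a $P_\alpha$-name for an ordinal below $\alpha$.
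- **(P2)** If $M\in s_p$ is small and $\alpha\in M$, then $a_p(\alpha)\in M$, and $p{\restriction}\alpha$ forces that $w_p(\alpha)$ is an $(M\cap V_\alpha)$-master for the preorder of $a_p(\alpha)$.

Put $q\le p$ if $s_q\supseteq s_p$ and, for all $\alpha\in\operatorname{dom}p$,
$$a_q(\alpha)=a_p(\alpha)\quad\text{and}\quad q{\restriction}\alpha\Vdash w_q(\alpha)\preceq w_p(\alpha).$$
Here and below, $\preceq$ denotes the preorder of the iterand in question.

Every $P_\alpha$-name for an ordinal below $\alpha$ is equivalent to one included in $V_\alpha$, and we always use such names. The poset $P_\alpha$ and the notion of an iterand at $\alpha$ depend only on $V_{\alpha+1}$, and they are definable from $\alpha$ in $V_\lambda$. If $V_\alpha$ is a transitive node, then $P_\alpha=P_\lambda\cap V_\alpha$.

We will often use the following observation:

> $(*)$ If $\beta>\alpha$ is inaccessible, requirement (P2) at $\alpha$ is the same for $M$ as for $M\cap V_\beta$.

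**Lemma 4.1.** *Let $p\in P_\lambda$ and $\alpha\in\operatorname{dom}p$. Suppose $e\le p{\restriction}\alpha$ in $P_\alpha$ and $e\Vdash\tau\preceq w_p(\alpha)$. Replacing $p{\restriction}\alpha$ by $e$ and $w_p(\alpha)$ by $\tau$ gives an extension of $p$.*

*Proof.* The nodes of $s_e$, followed by $V_\alpha$ and the later nodes of $s_p$, form an $\in$-increasing sequence. If $M\in s_p$ is small, then $M\cap V_\alpha\in s_e$. This gives closure and, by $(*)$, requirement (P2) below $\alpha$. At $\alpha$, use that extensions of masters are masters. At each later coordinate, the new restriction inductively extends the old one, so (P2) persists. ∎

Fix a transitive node $V_\alpha$ and an iterand $a$ at $\alpha$. By Lemma 4.1, restriction is a projection from the open set $\{p:\alpha\in\operatorname{dom}p,\ a_p(\alpha)=a\}$ onto $P_\alpha$. For a generic $G_\alpha\subseteq P_\alpha$, its quotient is
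$$R^a_\lambda(G_\alpha)=\{p\in P_\lambda:\alpha\in\operatorname{dom}p,\ a_p(\alpha)=a,\ p{\restriction}\alpha\in G_\alpha\}.$$
A generic filter on this quotient generates a $P_\lambda$-generic filter $G$ with $G\cap V_\alpha=G_\alpha$. By Lemma 4.1 and density, the values $w_p(\alpha)^{G_\alpha}$ of its members generate a $V[G_\alpha]$-generic filter on the preorder of $a$.

### The preservation theorem

**Theorem 4.2.** *Let $\lambda$ be inaccessible, and suppose that one of the following holds.*

*(i) $\gamma=0$, $V[G_\gamma]=V$, and $R_\lambda=P_\lambda$.*

*(ii) $V_\gamma$ is a transitive node, $G_\gamma\subseteq P_\gamma$ is generic, and $R_\lambda=R^a_\lambda(G_\gamma)$ for the trivial iterand $a$ at $\gamma$.*

*Let $r\in R_\lambda$, and let $M\in s_r$ be small with $\gamma\in M$. Then every dense subset of $R_\lambda\cap M$ that belongs to $V[G_\gamma]$ is predense below $r$ in $R_\lambda$.*

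We prove this together with the next lemma, by induction on $\lambda$. Case (i) of the induction hypothesis gives:

> $(**)$ If $V_\alpha$ is a transitive node, $M\ni\alpha$ is small, and $G_\alpha\subseteq P_\alpha$ is generic with $\langle M\cap V_\alpha\rangle\in G_\alpha$, then $M[G_\alpha]\prec V_\lambda[G_\alpha]$ and $M[G_\alpha]\cap V=M$.

Given $r\in P_\lambda$ and a small $M\in s_r$, let $V_\alpha$ be the last transitive node of $s_r$ before $M$, and let $N_1,\dots,N_l$ be the nodes strictly between $V_\alpha$ and $M$. If no transitive node precedes $M$, put $\alpha=0$ and let $N_1,\dots,N_l$ be all the nodes before $M$. In both cases $\alpha,N_1,\dots,N_l\in M$.

**Lemma 4.3.** *With this notation, let $d\in P_\lambda\cap M$ satisfy $N_1,\dots,N_l\in s_d$. If $\alpha>0$, assume also that $\alpha\in\operatorname{dom}d$, that $a_d(\alpha)=a_r(\alpha)$, and that $e\le d{\restriction}\alpha,r{\restriction}\alpha$ in $P_\alpha$ forces $\tau\preceq w_d(\alpha),w_r(\alpha)$. Then $d$ and $r$ have a common extension $q$, with $q{\restriction}\alpha=e$ if $\alpha>0$.*

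*Proof.* If $\alpha>0$, apply Lemma 4.1 with $e,\tau$ to both conditions, obtaining $d'\le d$ and $r'\le r$. Otherwise put $d'=d$ and $r'=r$. Every node of $s_{r'}$ before $M$ now belongs to $s_{d'}$.

Let $M=M_0,\dots,M_n$ be the maximal block of consecutive small nodes of $s_r$ starting at $M$. Call the nodes of $s_r$ after $M_n$ *upper*. If there are any, the first is a transitive node $W^*$. Call $V_\beta$ *new* if $\beta\in\operatorname{dom}d$ and $\beta>\alpha$. Put
$$s_q=s_{d'}\cup s_{r'}\cup\{M_i\cap W:i\le n,\ W\text{ new}\}.$$

To list $s_q$, first list $s_{d'}$, inserting $M_0\cap W,\dots,M_n\cap W$ just before each new $W$. Then list $M_0,\dots,M_n$ and the upper nodes. This sequence is $\in$-increasing. Indeed, the predecessor in $s_{d'}$ of a new $W$, if there is one, belongs to $M\cap W$. Also $M_i\cap W\in M_{i+1}\cap W$ for $i<n$, and $M_n\cap W\in W$. The last node of $s_{d'}$, if there is one, belongs to $M$.

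The transitive nodes of $s_q$ are those of $s_{r'}$ and the new ones. At the former, copy the iterands and names from $r'$. At a new $V_\beta$, use the iterand $a_d(\beta)=(\dot Q,\mathcal C)$. It belongs to every $M_i$, so $M_i\cap V_\beta\in\mathcal C$. Starting from $\tau_0=w_d(\beta)\in M_0$, choose names $\tau_{i+1}$ for $i\le n$ such that
$$\Vdash\tau_{i+1}\preceq\tau_i,\qquad\langle M_i\cap V_\beta\rangle\Vdash\text{“}\tau_{i+1}\text{ is an }(M_i\cap V_\beta)\text{-master”},$$
and $\tau_{i+1}\in M_{i+1}$ when $i<n$. This is possible because, by $(**)$, the condition $\langle M_i\cap V_\beta\rangle$ forces the value of $\tau_i$ into $M_i$. The definition of an iterand then supplies $\tau_{i+1}$, and elementarity lets us choose it in $M_{i+1}$ when $i<n$. Put $w_q(\beta)=\tau_{n+1}$.

We check closure and (P2) for each transitive $V_\beta\in s_q$ and each small $N\in s_q$, by induction on $\beta$. The induction also shows that $q{\restriction}\beta$ is a condition extending whichever of $d'{\restriction}\beta$ and $r'{\restriction}\beta$ are defined.

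If $V_\beta$ is upper, then $N\subseteq V_\beta$ or $N\in s_{r'}$, and the requirements hold.

Suppose $V_\beta$ is not upper. If $N$ is upper, $(*)$ lets us replace it by $N\cap W^*$, which is a node of $s_{r'}$ that is not upper. Three cases remain.

- If $N\in s_{d'}$, the requirements follow from those for $d'$.
- If $N=M_i$, they follow from those for $r'$ when $\beta\le\alpha$. When $V_\beta$ is new they hold by construction, since $q{\restriction}\beta\le\langle M_i\cap V_\beta\rangle$.
- If $N=M_i\cap W$, then either $N\subseteq V_\beta$ and there is nothing to check, or $V_\beta\in W$ and the requirements are the same as for $M_i$.

Thus $q$ is a condition extending $d'$ and $r'$. ∎

*Proof of Theorem 4.2.* Let $D\in V[G_\gamma]$ be dense in $R_\lambda\cap M$. Every extension of $r$ satisfies the same hypotheses, so it suffices to find $d\in D$ compatible with $r$ in $R_\lambda$.

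Take $\alpha,N_1,\dots,N_l$ as above. Then $\gamma\le\alpha$. If $\alpha=0$, choose $d\in D$ below $(\{N_1,\dots,N_l\},\emptyset,\emptyset)$ and apply Lemma 4.3.

Suppose $\alpha>0$. If $\alpha=\gamma$, we already have $G_\alpha$. If $\alpha>\gamma$, define $R_\alpha$ from $P_\alpha$ as $R_\lambda$ was defined from $P_\lambda$, and force with $R_\alpha$ below $r{\restriction}\alpha$ to obtain $G_\alpha$. The desired compatibility is absolute, so we may work in $V[G_\alpha]$. Since $r{\restriction}\alpha\in G_\alpha$, statement $(**)$ applies to $M$.

Let $Q$ be the preorder given by $a_r(\alpha)$, and put $\eta=w_r(\alpha)^{G_\alpha}$. By (P2), $a_r(\alpha)\in M$, and $\eta$ is a master for $M\cap V_\alpha$ and for each $N_i\cap V_\alpha$. Below, "local" means $(M\cap V_\alpha)$-local.

If $B\subseteq\alpha$ belongs to $M[G_\alpha]$, then $B\cap M$ is local. To see this, take a name $\dot B\in M$ and use the pairs $(\{e\},\xi)\in M$ with $e\Vdash\xi\in\dot B$.

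**Step 1: a condition in $M$ containing the nodes $N_i$.** Let $O$ be the open set of elements of $Q$ that are masters for all the $N_i\cap V_\alpha$. Let $O^\perp$ be the set of elements with no extension in $O$. The dense set $O\cup O^\perp$ belongs to $M[G_\alpha]$, so its trace on $M$ is local and dense in $Q\cap M$. Hence some $\xi_0$ in this trace is compatible with $\eta$. Since $\eta\in O$, we have $\xi_0\in O$.

There is $e_0\in G_\alpha$ which forces $\xi_0$ to be a master for all the $N_i\cap V_\alpha$, whose chain contains all these nodes, and which belongs to $R_\alpha$ if $\alpha>\gamma$. Indeed, a suitable extension of $r{\restriction}\alpha$ has these properties. By $(**)$, we can choose $e_0\in M$.

Let $d_0$ have chain $s_{e_0}\cup\{V_\alpha,N_1,\dots,N_l\}$, with
$$d_0{\restriction}\alpha=e_0,\qquad a_{d_0}(\alpha)=a_r(\alpha),\qquad w_{d_0}(\alpha)=\check\xi_0.$$
By the choice of $e_0$ and $(*)$, this is a condition. It belongs to $R_\lambda\cap M$.

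If $\alpha=\gamma$, then $Q$ is trivial. Take any $d\in D$ below $d_0$ and apply Lemma 4.3, with $e\in G_\gamma$ a common extension of $d{\restriction}\gamma$ and $r{\restriction}\gamma$. This finishes that case. Assume from now on that $\alpha>\gamma$.

**Step 2: projecting $D$ to $Q$.** Let $Y$ be the set of $\xi\in M\cap\alpha$ for which there are $d\in D$ and $e\in G_\alpha\cap M$ with
$$d\le d_0,\qquad e\le d{\restriction}\alpha,\qquad e\Vdash w_d(\alpha)=\xi.\tag{3}$$

*The set $Y$ is local.* In case (ii), fix a $P_\gamma$-name $\dot D$ for $D$. Use the pairs $(\{g,e\},\xi)$ with $g\in P_\gamma$, $e\in P_\alpha\cap M$ and $\xi\in M\cap\alpha$ such that some $d\in P_\lambda\cap M$ satisfies (3) and $g\Vdash d\in\dot D$. This set of pairs belongs to $V$. It is included in $V_{\sup(M\cap\alpha)}$, because $\gamma\in M\cap\alpha$. In case (i), omit $g$ and require $d\in D$.

*The set $Y$ is dense below $\xi_0$ in $Q\cap M$.* Let $\xi_1\preceq\xi_0$ belong to $M$, and choose $e_1\le e_0$ in $G_\alpha\cap M$ forcing this inequality. Let $D^*$ be the set of $e\in R_\alpha\cap M$ such that, for some $d\in D$ and $\xi\in M\cap\alpha$, condition (3) holds and $e\Vdash\xi\preceq\xi_1$. Then $D^*\in V[G_\gamma]$.

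Given $e_2\le e_1$ in $R_\alpha\cap M$, use Lemma 4.1 to put $e_2$ and $\check\xi_1$ into $d_0$, and extend the result to some $d\in D$. By $(**)$, some extension of $d{\restriction}\alpha$ in $R_\alpha\cap M$ decides $w_d(\alpha)$. That extension belongs to $D^*$. Thus $D^*$ is dense below $e_1$ in $R_\alpha\cap M$.

Add to $D^*$ the members of $R_\alpha\cap M$ incompatible with $e_1$ in $R_\alpha$. By $(**)$, the result is dense in $R_\alpha\cap M$. By the induction hypothesis for $\alpha$ and the node $M\cap V_\alpha$, it is predense below $r{\restriction}\alpha$. So $G_\alpha$ meets it. Since $e_1\in G_\alpha$, the filter $G_\alpha$ meets $D^*$. This gives $\xi\in Y$ with $\xi\preceq\xi_1$.

**Step 3: amalgamation.** The set
$$Y\cup\{\xi\in M\cap\alpha:\xi\text{ is incompatible with }\xi_0\text{ in }Q\}$$
is local and dense in $Q\cap M$. A common extension of $\eta$ and $\xi_0$ is an $(M\cap V_\alpha)$-master, so it is compatible with a member $\xi$ of this set. Necessarily $\xi\in Y$.

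Let $d\in D$ witness $\xi\in Y$. Then $d\le d_0$, $d{\restriction}\alpha\in G_\alpha$, and $w_d(\alpha)^{G_\alpha}$ is compatible with $w_r(\alpha)^{G_\alpha}$. So Lemma 4.3 applies with some $e\in G_\alpha$. The resulting common extension of $d$ and $r$ restricts to $e$, so it belongs to $R_\lambda$. ∎

**Corollary 4.4.** *For every small node $M$, each $p\in P_\lambda\cap M$ is compatible with $\langle M\rangle$, and every dense subset of $P_\lambda\cap M$ is predense below $\langle M\rangle$. In particular, $P_\lambda$ is proper.*

*Proof.* Apply Lemma 4.3 and Theorem 4.2(i) with $r=\langle M\rangle$. ∎

## 5. The model

Let $\kappa$ be measurable, and let $j:V\to V'$ be the ultrapower by a normal measure on $\kappa$. Put $\lambda=j(\kappa)$ and $P=P_\kappa$, and let $G\subseteq P$ be generic. We show that $V[G]$ satisfies Theorem 1.1.

The model $V'$ is closed under $\kappa$-sequences in $V$ and includes $V_{\kappa+1}$. So $P_\kappa$ and the iterands at $\kappa$ are the same in $V$ and $V'$. Also, $V[G]$ and $V'[G]$ have the same subsets of $\kappa$. In $V'$, the poset $j(P)$ is $P_\lambda$, and $V_\kappa$ is a transitive node.

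For an iterand $a$ at $\kappa$, let $R^a$ be the quotient $R^a_\lambda(G)$ computed in $V'[G]$. Forcing with $R^a$ over $V[G]$ gives a $V'$-generic filter $G'\subseteq j(P)$ with $G'\cap V_\kappa=G$. Since $j$ fixes $P$ pointwise, it lifts to
$$j:V[G]\to V'[G'].$$
Moreover, $V'[G']$ contains a $V'[G]$-generic filter for the preorder of $a$.

**Lemma 5.1.** *In $V[G]$, every bounded subset of $\kappa$ has a name in $V_\kappa$, and $\kappa=\aleph_2=2^{\aleph_0}$.*

*Proof.* Properness preserves $\omega_1$. The cardinal $\kappa$ remains regular, since it is the critical point of a lifted embedding.

A bounded $x\subseteq\kappa$ has a name $\dot x\subseteq V_\kappa$. This name belongs to $j(V_\kappa)$, and $j(x)=x=\dot x^{G'}$. By elementarity, $x$ has a name in $V_\kappa$. Thus $2^{\aleph_0}\le\kappa$.

There are unboundedly many transitive nodes for $\kappa$. A condition can be extended by putting any sufficiently high one on top, with the trivial iterand. Hence unboundedly many $V_\alpha$ occur in conditions of $G$. Fix one of them, and consider the sets $M\cap V_\alpha$, where $M\ni\alpha$ is a small node occurring in $G$.

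By Corollary 4.4, these sets cover $V_\alpha$. They are also linearly ordered by inclusion. Indeed, put two such nodes and $V_\alpha$ in one chain, and intersect both nodes with the next transitive node after $V_\alpha$, if there is one. The results lie in the same block of consecutive small nodes, so one includes the other.

The union of a family of countable sets linearly ordered by inclusion has size at most $\aleph_1$. Therefore $\kappa=\aleph_2$.

Finally, choose $h:\kappa\to2^{<\omega}$ in $V$ with $h[\omega]=2^{<\omega}$, and put $\xi\preceq\eta$ iff $h(\xi)\supseteq h(\eta)$. This version of Cohen forcing gives an iterand, since every dense subset of its trace on a small node is dense in the whole preorder. For this iterand, $V'[G']$ contains a real outside $V'[G]$, and hence outside $V[G]$. If CH held in $V[G]$, then $j$ would fix an enumeration of the reals in type $\omega_1$, so no such real could exist. ∎

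Let $R$ be $R^a$ for the trivial iterand. In $V[G]$, define
$$I=\{t\subseteq\kappa:\ \Vdash_R\kappa\notin j(t)\}.$$
Since $j$ has critical point $\kappa$, this is a proper, normal, $\kappa$-complete ideal containing the singletons.

Fix a sufficiently large regular $\theta$. For a name $\dot t\subseteq V_\kappa$ we have $j(\dot t^G)=j(\dot t)^{G'}$. Consequently $R$, $I$ and the relation $p\Vdash_R\kappa\in j(t)$ are definable in $H(\theta)^{V[G]}$ from $G$ and the ground-model map $j{\restriction}V_{\kappa+1}$. The next proof uses the usual correspondence between $R$ and the positive sets; compare [3].

**Lemma 5.2.** *In $V$, let $M\prec H(\theta)$ be countable with $j{\restriction}V_{\kappa+1}\in M$. If $\langle M\cap V_\kappa\rangle\in G$, then*
$$N=M[G]\cap H(\kappa^+)^{V[G]}$$
*is a good model for $I$. Consequently (H) holds in $V[G]$.*

*Proof.* By Corollary 4.4, $M[G]\cap V=M$. Also $M[G]\prec H(\theta)^{V[G]}$ contains $R$ and $I$. Thus $N$ is a model in the sense of Section 2.

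The set $M'=M\cap j(V_\kappa)$ is a countable elementary submodel of $j(V_\kappa)$. By the closure of $V'$, it is a small node for $\lambda$ in $V'$. We have $R\cap M[G]=R\cap M'$.

Let $r\in R$ have chain $\{M\cap V_\kappa,V_\kappa,M'\}$, with the trivial iterand and the name $\check0$ at $\kappa$. By Lemma 4.3, $r$ is compatible in $R$ with every member of $R\cap M'$. By Theorem 4.2(ii), applied in $V'$, every dense subset of $R\cap M'$ in $V'[G]$ is predense below $r$. Every subset of $M'$ in $V[G]$ belongs to $V'[G]$, since $M'$ is countable in $V'$.

For each $p\in j(P)$, choose $f_p:\kappa\to P$ in $V$ with $j(f_p)(\kappa)=p$. We can take the map $p\mapsto f_p$ in $M$. For $p\in R$, put $A_p=\{\xi<\kappa:f_p(\xi)\in G\}$. Then
$$\Vdash_R\ \bigl(\kappa\in j(A_p)\iff p\in G'\bigr).\tag{4}$$
We show that $A_r$ satisfies (E1) and (E2).

If $t\in N^+$, elementarity gives $p\in R\cap M'$ forcing $\kappa\in j(t)$. A common extension of $p$ and $r$ forces $\kappa\in j(t\cap A_r)$. This proves (E1).

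Let $D\subseteq N^+$ be dense, and put
$$D'=\{p\in R\cap M':p\Vdash\kappa\in j(t)\text{ for some }t\in D\}.$$
Given $p\in R\cap M'$, we have $A_p\in N^+$, so there is $t\in D$ with $t\subseteq A_p$. By (4), any condition forcing $\kappa\in j(t)$ is compatible with $p$. By elementarity, $p$ has an extension in $D'$.

Thus $D'$ is dense in $R\cap M'$, and so it is predense below $r$. Hence $r\Vdash\kappa\in j(\bigcup D)$. By (4), $A_r\setminus\bigcup D$ is null. This proves (E2). Removing the null sets in $N$ from $A_r$ gives a generic set for $N$.

For (H), take any condition and any name for an element of $H(\kappa^+)$. Choose $M$ as above containing both, and use Corollary 4.4 to extend the condition below $\langle M\cap V_\kappa\rangle$. ∎

**Lemma 5.3.** *In $V[G]$, for every rich triple $(K,A,\mathcal S)$ there is an uncountable $K$-clique included in $A$.*

*Proof.* By Lemma 5.2 and Proposition 2.6, rich triples exist in every extension by $P$. So we can choose a name for the given triple which every condition forces to be rich. Let $\dot Q$ name the associated poset of Definition 3.1. We first turn $\dot Q$ into an iterand.

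In $V$, choose $\mathfrak M\prec H(\theta)$ of size $\kappa$, closed under countable sequences, with $V_\kappa\subseteq\mathfrak M$. Require that these names and $j{\restriction}V_{\kappa+1}$ belong to $\mathfrak M$. Let $\Sigma=\{\sigma_\xi:\xi<\kappa\}$ be the set of names in $\mathfrak M$ that are forced to belong to $\dot Q$. Then
$$Q\cap\mathfrak M[G]=\{\sigma_\xi^G:\xi<\kappa\}.$$
Let $\dot Q_0\subseteq V_\kappa$ name the preorder on $\kappa$ in which $\xi\preceq\eta$ iff $\sigma_\xi^G\le_Q\sigma_\eta^G$.

Consider the countable $M\prec\mathfrak M$ in $V$ that contain the same parameters and satisfy $\Sigma\cap M=\{\sigma_\xi:\xi\in M\cap\kappa\}$. They form a club. Their intersections with $V_\kappa$ therefore include a club $\mathcal C$ of small nodes.

*We claim that $a=(\dot Q_0,\mathcal C)$ is an iterand.* Take such an $M$, and for this verification let $G$ be any generic filter containing $\langle M\cap V_\kappa\rangle$. By Lemma 5.2, $N=M[G]\cap H(\kappa^+)^{V[G]}$ is good. It contains the rich triple, and
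$$Q\cap N=\{\sigma_\xi^G:\xi\in M\cap\kappa\}.$$

Put $\delta=\sup(M\cap\kappa)$. The $(M\cap V_\kappa)$-local sets are indexed by members of the ground model's $V_{\delta+1}$, which has size less than $\kappa$. So there are at most $\aleph_1$ of them in $V[G]$. Each local dense $Y\subseteq Q_0\cap M$ gives a dense subset $\{\sigma_\zeta^G:\zeta\in Y\}$ of $Q\cap N$. Let $\mathcal D$ be the family of these subsets.

Since $M\in\mathfrak M$, the countable set $Q\cap N$ belongs to $\mathfrak M[G]$, and so does an enumeration of it. Relative to this enumeration, $\mathcal D$ is coded by a subset of $\omega_1$. By Lemma 5.1, $\mathcal D\in\mathfrak M[G]$.

Let $\xi\in M\cap\kappa$. By Proposition 3.3, $\sigma_\xi^G$ has an extension below which every member of $\mathcal D$ is predense. Since $\mathfrak M[G]\prec H(\theta)^{V[G]}$, there is such an extension of the form $\sigma_\eta^G$. By elementarity again, members of $Q\cap\mathfrak M[G]$ that are compatible in $Q$ have a common extension in $\mathfrak M[G]$. Thus $\eta\preceq\xi$ is an $(M\cap V_\kappa)$-master. This proves the claim.

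Return to the original $G$, and force with $R^a$ to obtain $j:V[G]\to V'[G']$. Let $H\in V'[G']$ be the resulting $V'[G]$-generic filter on $Q_0$. The map $\xi\mapsto X_{\sigma_\xi^G}$ is coded by a subset of $\kappa$, so it belongs to $V'[G]$. Hence
$$X=\bigcup_{\xi\in H}X_{\sigma_\xi^G}$$
belongs to $V'[G']$. It is a $K$-clique included in $A$. By Lemma 3.2 and the elementarity of $\mathfrak M[G]$, it is unbounded in $\kappa$.

Since $j(P)$ is proper in $V'$, the ordinal $\kappa$ has uncountable cofinality in $V'[G']$. So $X$ is uncountable there. Finally, $K\subseteq j(K)$ and $A\subseteq j(A)$. Thus $V'[G']$ satisfies that there is an uncountable $j(K)$-clique included in $j(A)$. The lemma follows by elementarity. ∎

**Proof of Theorem 1.1.** The forcing $P_\kappa$ has cardinality $\kappa$ and is proper by Corollary 4.4. It forces $2^{\aleph_0}=\aleph_2=\kappa$ by Lemma 5.1, and the ideal $I$ satisfies (H) by Lemma 5.2.

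Given $c:[\omega_2]^2\to\omega$ in the extension, take the rich triple of Proposition 2.6. Lemma 5.3 gives an uncountable clique $X\subseteq A$. By Proposition 2.6, this set witnesses (b). If $c$ has finite range, then $c$ takes at most two values on $[X]^2$, which proves (a). ∎

## References

1. P. Erdős and A. Hajnal, *Unsolved problems in set theory*, Proc. Sympos. Pure Math. 13, Part I, Amer. Math. Soc., 1971, 17–48.
2. P. Erdős, A. Hajnal and R. Rado, *Partition relations for cardinal numbers*, Acta Math. Acad. Sci. Hungar. 16 (1965), 93–196.
3. M. Foreman, *Ideals and generic elementary embeddings*, in Handbook of Set Theory, Springer, 2010.
4. F. Galvin and S. Shelah, *Some counterexamples in the partition calculus*, J. Combin. Theory Ser. A 15 (1973), 167–174.
5. W. Mitchell, *Adding closed unbounded subsets of $\omega_2$ with finite forcing*, Notre Dame J. Formal Logic 46 (2005), 357–371.
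6. I. Neeman, *Forcing with sequences of models of two types*, Notre Dame J. Formal Logic 55 (2014), 265–298.
7. D. Raghavan and S. Todorcevic, *Proof of a conjecture of Galvin*, Forum Math. Pi 8 (2020), e15.
8. S. Shelah, *Was Sierpiński right? I*, Israel J. Math. 62 (1988), 355–380.
9. S. Shelah, *Strong partition relations below the power set: consistency. Was Sierpiński right? II*, in Sets, Graphs and Numbers, Colloq. Math. Soc. János Bolyai 60, 1992; arXiv:math/9201244.
10. S. Shelah, *Proper and Improper Forcing*, 2nd ed., Springer, 1998.
11. S. Shelah, *Was Sierpiński right? IV*, J. Symbolic Logic 65 (2000), 1031–1054.
12. S. Shelah, *Consistency of square bracket partition relation*, arXiv:2601.02923, 2026.
13. W. Sierpiński, *Sur un problème de la théorie des relations*, Ann. Scuola Norm. Sup. Pisa (2) 2 (1933), 285–287.
14. S. Todorcevic, *Partitioning pairs of countable ordinals*, Acta Math. 159 (1987), 261–294.
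15. S. Todorcevic, *Some partitions of three-dimensional combinatorial cubes*, J. Combin. Theory Ser. A 68 (1994), 410–437.
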